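\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{Def}{Definition}

\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cE{\mathcal{E}}
\def\Z{\mathbb{Z}}
\def\E{{\sf E}}
\def\PP{{\sf P}}
\def\ord{{\sf ord}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title{Horton laws and attraction properties\\ of the uniform spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Horton laws for the uniform spanning tree of $\Z^2$, viewed as a river network that drains to infinity. There is a constant $R>2$ such that the ratios of the numbers, mean lengths, and mean drainage areas of streams of consecutive orders converge to $R$, $R^{5/8}$, and $R$. The Tokunaga coefficients are asymptotically Toeplitz. Under consecutive Horton pruning, the tree drained by a typical stream converges to a prune-invariant measure that is not Galton-Watson. None of these limits depends on the threshold rule that determines where channels begin.
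\end{abstract}

\section{Introduction and motivation}
Horton \cite{Horton} observed that the number of streams in a river basin decreases geometrically with their order, while their mean length increases geometrically. Finding conditions that produce these laws is a basic problem in the theory of random self-similar trees \cite{KZsurvey,KZF}.

The classical answers concern trees that do not have to fit in space. Shreve \cite{Shreve} found the bifurcation ratio $4$ for uniform binary trees. Burd, Waymire, and Winn \cite{BWW} related it to the invariance of the critical binary Galton-Watson tree under {\it Horton pruning}. Kovchegov and Zaliapin \cite{KZ} described the invariants and attractors of this operation among Galton-Watson measures under a regularity condition; see \cite{KXZ,Kh1,Kh2} for later work. They also proved a Horton law in the root sense for Kingman's coalescent \cite{KZking}. Real basins, however, share their divides and tile the plane. Saha \cite{Saha} points to this constraint as the obstacle to proving Horton laws for drainage models, which have mostly been studied by simulation and scaling arguments \cite{DR}.

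The spatial counterpart of Shreve's model makes all drainage patterns of a lattice equally likely. This is the {\it uniform spanning tree} (UST), considered as a river network by Manna, Dhar, and Majumdar \cite{MDM}. Its growth exponent $5/4$ and its conformally invariant scaling limit are known \cite{Kenyon,Schramm,LSW}. They do not by themselves give a Horton law, since the order of a stream depends on the tree at every scale down to the lattice spacing. We know of no earlier proof of a Horton law for the UST, even in the root sense. This paper proves the laws in their ratio form.

\subsection{Horton laws}
Direct the UST of $\Z^2$ towards infinity. As in hydrology, we select the channels by a threshold rule (Def.~\ref{def:net}). For example, one may keep all vertices, or those that drain at least a given area. Let $N_k$ be the number of streams of order $k$ per unit area, $L_k$ their mean length, and $V_k$ their mean drainage area. Theorem~\ref{thm:Horton} shows that
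\[\frac{N_k}{N_{k+1}}\to R,\qquad \frac{L_{k+1}}{L_k}\to R^{5/8},\qquad \frac{V_{k+1}}{V_k}\to R,\]
with the same $R\in(2,\infty)$ for every threshold rule. It also gives Hack's law $L_k\sim{\rm const}\cdot V_k^{5/8}$. The relations among the three ratios are those predicted by the scaling theory of Dodds and Rothman \cite{DR}, where the existence of the ratios is an assumption.

\subsection{Toeplitz property}
The Tokunaga coefficient $T_{i,j}$ is the mean number of side tributaries of order $i$ of a stream of order $j$. Theorem~\ref{thm:Tok} shows that $T_{i,i+k}$ converges to a limit $T_k$ as $i\to\infty$, and that
\[\frac2R+\sum_{k\ge1}T_kR^{-k}=1,\qquad (T_1+\dots+T_k)^{1/k}\to R^{5/8}.\]
For comparison, the critical binary Galton-Watson tree has $R=4$ and $T_k=2^{k-1}$, with growth rate $R^{1/2}$.

\subsection{Invariance and attraction}
Theorem~\ref{thm:attr} is the analog for the UST of the attraction theorems of \cite{BWW,KZ}. Start with the law of the tree drained by a typical stream, prune, condition on survival, and repeat. The iterates converge to a single prune-invariant measure, whatever the threshold rule.

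\subsection{Method}
All three results follow from Thm.~\ref{thm:approx}. After many prunings, any threshold network coincides in a large box, with high probability, with a pruning of the network fed by sparse independent sources. The latter is governed by the scaling limit.

A disagreement between two networks at a high order can be traced upstream through all lower orders, which produces a {\it ladder} of nested basins. We show that the number of relevant ladders with $m$ steps grows at an arbitrarily small exponential rate. On the other hand, resampling the side basins destroys a given ladder with probability at least $1-e^{-cm}$. The first estimate rests on an inequality for disjoint basins, which combines negative association with planarity. The second is a local modification argument in the spirit of Aizenman and Grimmett \cite{AG}, carried out at every scale.

\section{Preliminaries}
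\subsection{The uniform spanning tree}
Let $\cU$ be the UST of $\Z^2$. It is translation invariant and almost surely has one end \cite{Pemantle,BLPS}. Thus every vertex $v$ has a {\it parent} $v^+$, the next vertex on its path to infinity, and $v$ is a {\it child} of $v^+$. The vertices also carry independent {\it marks}, uniform on $[0,1]$ and independent of $\cU$.

Let $B(v)$ be the finite set of vertices whose paths to infinity visit $v$, including $v$ itself. We write $|\cdot|$ for the maximum norm and put
\[Q(z,L)=\{u\in\Z^2:|u-z|\le L\},\qquad Q(L)=Q(0,L),\qquad r(v)=\max_{u\in B(v)}|u-v|.\]
The {\it shape} of $B(v)$ is this set together with the edge $vv^+$. A given shape occurs exactly when all its other boundary edges are absent from $\cU$. The {\it basin} of $v$ is its shape together with the tree and the marks inside; it has {\it outlet} $v$ and {\it radius} $r(v)$. Two basins are either nested or disjoint. For a shape $S$, let $\PP_S$ be the law of the marked UST of the graph induced on $S$, rooted at the outlet.

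A {\it segment} is a finite path directed downstream. Its {\it tributaries} are the vertices off the segment whose parents are non-initial vertices of the segment.

A finite connected graph is {\it flat} on a planar set if the lattice points of that set are among its vertices and have the same edges as in $\Z^2$. A {\it boundary condition} on a box is an identification of some of its boundary vertices. We use the following known facts.

\begin{itemize}
\item[(U1)] {\it Markov property and Wilson's algorithm} \cite{Wilson,BLPS}. Conditioning on the presence or absence of edges amounts to contracting or deleting them. In particular, the tree in a box, given the outside, is a UST with a boundary condition. Given that disjoint shapes $S_i$ occur, and given everything outside them, their insides are independent with laws $\PP_{S_i}$. The UST of a finite graph can be grown from any root by successive loop-erased random walks.

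\item[(U2)] {\it Negative association} \cite{FM,BLPS}. Two increasing events, or two decreasing events, that depend on disjoint sets of edges are negatively correlated. Hence conditioning on the presence of some edges stochastically decreases the others.

\item[(U3)] {\it Two-arm bound} \cite{ABNW}. For every $\epsilon>0$ there is $K$ such that for all $L\ge1$, with probability at least $1-\epsilon$, we have $B(v)\subset Q(KL)$ for all $v\in Q(L)$.

\item[(U4)] {\it Disjoint trunks} \cite[Sect.~10]{Schramm}. For all $\epsilon,M>0$ there is $\beta>0$ such that for all large $L$ the following holds with probability at least $1-\epsilon$. If $z\in Q(ML)$ lies on a path of $\cU$ with both ends at distance at least $L$ from $z$, then every vertex of $Q(z,\beta L)$ is joined to $z$ by $\cU$ inside $Q(z,L/4)$.

\item[(U5)] {\it Lengths} \cite[Sect.~2]{BCK}. For $L,\lambda\ge1$, with probability at least $1-C\exp(-c\lambda^c)$, all paths of $\cU$ in $Q(2L)$ have length at most $\lambda L^{5/4}$, and those of diameter at least $L/2$ have length at least $L^{5/4}/\lambda$.

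\item[(U6)] {\it Scaling limit} \cite{LSW,LV,BCK,HS}. Take a fixed number of independent uniform vertices of $Q(L)$ and the union of their paths to infinity. As $L\to\infty$, its combinatorial type, the positions of its branch points divided by $L$, and its finite edge lengths divided by $L^{5/4}$ converge jointly in law. The limit is binary, and the sampled points are its leaves.
\end{itemize}

Fact (U4) is the discrete form of Schramm's theorem that the trunk and the dual trunk of the scaling limit are disjoint. Indeed, if its conclusion fails at $z$, then a path of the dual tree passes through $Q(z,\beta L)$ and has both ends on the boundary of $Q(z,L/4)$.

\subsection{Networks, Horton pruning, orders}
\begin{Def}[{\bf Networks}]\label{def:net}
A {\rm network} is a non-empty random set $A\subset\Z^2$, closed under $v\mapsto v^+$, such that the event $v\in A$ is a measurable, translation invariant property of the basin of $v$. It is a {\rm threshold network} if this property is to contain a subtree from a fixed family of finite unrooted marked lattice trees.
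\end{Def}

Networks correspond to the hereditary properties of Duquesne and Winkel \cite{DW}. Examples of threshold networks are $\Z^2$, the sets $\{v:|B(v)|\ge a\}$, and the {\it Bernoulli networks}
\[Z^p=\{v:B(v)\text{ contains a vertex with mark at most }p\}.\]

A {\it basin of $A$} is a basin whose outlet is in $A$. Let $c_A(v)$ be the number of children of $v$ in $A$. A {\it head} of $A$ is a vertex $v\in A$ with $c_A(v)=0$. The density of heads and the {\it scale} of $A$ are
\be\label{eq:N}
N(A)=\PP(0\text{ is a head of }A)=\E\,(c_A(0)-1)_+,\qquad \ell(A)=N(A)^{-1/2}.
\ee
The two expressions for $N(A)$ agree because $\E\,c_A(0)=\PP(0\in A)$ by translation invariance.

\begin{Def}[{\bf Horton pruning and orders}]
The Horton pruning of $A$ is the network
\[\cR(A)=\{v:B(v)\text{ contains at least two heads of }A\}.\]
We put $A_k=\cR^{k-1}(A)$ and $\ord_A(v)=\max\{k:v\in A_k\}$, with order $0$ outside $A$. A {\rm stream} of order $k$ is a connected component of $A_k\setminus A_{k+1}$ in $\cU$.
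\end{Def}

This is the usual Horton-Strahler order: for $k\ge1$, a vertex is in $A_{k+1}$ if and only if it has a child in $A_{k+1}$ or two children in $A_k$. A stream of order $k$ is a segment that starts at a head of $A_k$. We call its last vertex the outlet of the stream.

A network is {\it admissible} if it is obtained from a threshold network by finitely many prunings. Its rule assigns an order to every finite rooted marked lattice tree, and passing to a subtree with the same orientation does not increase the order. We need one more property.

\begin{itemize}
\item[(O)] Suppose that a subtree containing the root has at most $n$ leaves, and that all trees hanging from it have order at most $k$. Then the whole tree has order at most $k+1+\log_2n$.
\end{itemize}

Indeed, what survives $k$ prunings lies in that subtree. Applied to the path between two roots, (O) shows that a change of root raises the order by at most one.

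\subsection{Stream statistics and Tokunaga coefficients}
For a network $A$, let $N_k=N(A_k)$. This is the density of streams of order $k$. Means over streams are ratios of densities: for example,
\[V_k=N_k^{-1}\,\E\big[|B(0)|;\ 0\text{ is the outlet of a stream of order }k\big].\]
The mean length $L_k$ is defined in the same way. As in \cite{KZ}, the {\it Tokunaga coefficients} are
\[T_{i,j}=N_j^{-1}\,\PP\big(\ord_A(0)=i,\ \ord_A(0^+)=j\big)-2\delta_{i,j-1},\qquad 1\le i<j.\]
The {\it tree of a stream} with outlet $v$ is the combinatorial tree $A\cap B(v)$, planted at $v^+$, after series reduction. Let $\mu_A(T)$ be the proportion of streams, of all orders, whose tree is $T$. On finite trees, $\cR$ removes the leaves and applies series reduction, and $\phi$ denotes the empty tree. The definitions give
\be\label{eq:push}
\mu_{\cR(A)}(T)=(\cR_*\mu_A)(T\mid T\ne\phi).
\ee

\subsection{Conventions}
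The constants $C,c>0$ may depend on parameters that have been explicitly fixed, but never on the network, the order, or the scale. A family of random variables is {\it tame} if each of its moments is bounded by such a constant. Sums and products of tame variables are tame. So is the sum of the translates of a tame variable over boxes of radius $\ell$ covering $Q(Y\ell)$, if $Y$ is tame.

\section{Main results}

\subsection{Decoupling}
\begin{lem}[{\bf Mixing}]\label{lem:mix}
Let $L\ge1$ and $K\ge2$. Under any boundary condition on $Q(KL)$, the law of the marked tree in $Q(L)$ is within total variation distance $CK^{-2}$ of its law under $\cU$.
\end{lem}
\begin{proof}
By (U1) and (U2), both laws lie stochastically between the wired and the free UST of $Q(KL)$. By monotone coupling, it suffices to show that the free and wired probabilities of each edge of $Q(L)$ differ by $O((KL)^{-2})$. These probabilities are effective resistances. In $\Z^2$ the resistance across an edge is $1/2$. At distance $t$ from the edge, the corresponding potential is $O(t^{-1})$ and its gradient is $O(t^{-2})$. Cutting it off at distance of order $KL$ shows, by Dirichlet's principle, that the wired resistance is at least $1/2-C(KL)^{-2}$. By planar duality the free resistance is at most $1/2+C(KL)^{-2}$.
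\end{proof}

Two disjoint basins are {\it separated} if no edge of $\Z^2$ joins them. In the next lemma, a family of basins is a measurable set of possible basins with outlets in a fixed finite set.

\begin{lem}[{\bf Disjoint basins}]\label{lem:disj}
\begin{itemize}
\item[(a)] Let $X_i$ be the number of basins of a family $\cE_i$ that occur. The expected number of $m$-tuples of pairwise separated basins, the $i$-th of which is in $\cE_i$, is at most $\prod_{i=1}^m\E X_i$.
\item[(b)] Every finite set of disjoint basins splits into four classes of pairwise separated basins.
\item[(c)] Let $\pi$ be the probability that a basin of $\cE$ occurs. Let $X$ count the minimal ones, which have no proper sub-basin in $\cE$. Then $\pi\ge\E X/(\E X+7)$, so that $\E X\le14\pi$ if $\pi\le1/2$. The probability that $4k$ disjoint basins of $\cE$ occur is at most $(\E X)^k/k!$.
\item[(d)] The probability that some shape $S$ with $\PP_S(\cE)\ge\theta$ occurs is at most $\pi/\theta$.
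\end{itemize}
\end{lem}
\begin{proof}
(a) Separated shapes have disjoint sets of boundary edges. By (U2), the probability that they all occur is at most the product of their probabilities. By (U1), their insides are then independent. Now sum over the shapes.

(b) Contracting the basins shows that their adjacency graph is planar, hence four-colorable.

(c) Minimal basins are disjoint, and minimality is a property of the basin itself. By planarity, at most $6X$ ordered pairs of them are adjacent. So (a) gives $\E X^2\le(\E X)^2+7\E X$, and the first claim follows from the Cauchy-Schwarz inequality. Every basin of $\cE$ contains a minimal one, so (a) and (b) give the last claim.

(d) Among the occurring shapes with $\PP_S(\cE)\ge\theta$, select the one with the most vertices, breaking ties by a fixed order. Whether an occurring shape is selected does not depend on its inside. Hence the selected basin is in $\cE$ with conditional probability at least $\theta$.
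\end{proof}

\subsection{The scale of a network}
\begin{lem}[{\bf One scale}]\label{lem:scale}
The following hold uniformly over networks $A$, with $\ell=\ell(A)$ and $y\ge1$.
\begin{itemize}
\item[(a)] The probability that $A$ meets $Q(\delta\ell)$ tends to $0$ as $\delta\to0$ with $\delta\ell\ge1$.
\item[(b)] Under any boundary condition, $Q(y\ell)$ contains a basin of $A$ with probability at least $1-Ce^{-cy^2}$.
\item[(c)] There is an event determined in $Q(2y\ell)$, of probability at most $Ce^{-cy}$ under any boundary condition on that box, outside which every segment in $Q(y\ell)$ of diameter at least $y\ell/8$ has a tributary in $A$.
\item[(d)] The number of heads in $Q(\ell)$, the sum $\sum_{v\in Q(\ell)}(c_A(v)-1)_+$, and $\max\{r(v)/\ell:v\in Q(\ell)\setminus A\}$ are tame.
\item[(e)] $\sqrt2\,\ell\le\ell(\cR(A))\le C_1\ell$ for an absolute constant $C_1$.
\end{itemize}
\end{lem}
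\begin{proof}
(a) Every basin of $A$ contains a head. By (U3), the probability is at most $\epsilon+9K^2\delta^2$.

(b) By Lem.~\ref{lem:disj}(c), $Q(\ell)$ contains a head with probability at least $1/8$. By (U3) and Lem.~\ref{lem:mix}, a box of radius $C\ell$ contains a basin of $A$ with probability at least $1/16$ under any boundary condition. For large $y$ there are $cy^2$ disjoint such boxes in $Q(y\ell)$.

(c) We may assume that $y$ is large. Fix a large $K$, take $\beta$ from (U4) with $\epsilon=K^{-2}$ and $M=1$, and let $L=\lambda\ell$. Call a point $x$ {\it good} if, for every $z\in Q(x,L)$, the implication in (U4) holds and $Q(z,\beta L)$ contains a basin of $A$. This event is determined in $Q(x,3L)$. By (b) and Lem.~\ref{lem:mix}, for a large constant $\lambda$ the point $x$ is bad with probability at most $CK^{-2}$ under any boundary condition on $Q(x,3KL)$.

Suppose that a segment visits $z\in Q(x,L)$, where $x$ is good, and that both its ends are at distance at least $L$ from $z$. A basin of $A$ in $Q(z,\beta L)$ is disjoint from the segment, since otherwise it would contain the initial vertex. It is joined to $z$ inside $Q(z,L/4)$, so it drains into an interior vertex of the segment. Thus the segment has a tributary in $A$.

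Now take a segment of diameter at least $y\ell/8$ without such tributaries, and shorten it so that its ends realize the diameter. Let $x_0$ be the point of $\lfloor L\rfloor\Z^2$ nearest to its first vertex. Let $x_{k+1}$ be the grid point nearest to its last vertex in $Q(x_k,4KL)$, stopping if that vertex is the final one. We obtain at least $n=\lfloor cy/(K\lambda)\rfloor$ points at mutual distances at least $(4K-2)L$, all but two of which are bad. Each point has at most $CK$ possible successors. The probability that such a sequence exists is at most
\[Cy^2n^2(CK)^n(CK^{-2})^{n-2}.\]
This is exponentially small in $y$ if $K$ is large enough.

(d) The first claim follows from Lem.~\ref{lem:disj}(c), and the third from (c). The sum in the second is at most the largest number of disjoint basins of $A$ with outlets in $Q(\ell+1)$. If $\ell$ is bounded there is nothing to prove. Otherwise, use (a) to cover this box by boundedly many boxes, each meeting $A$ with probability at most $1/2$, and apply Lem.~\ref{lem:disj}(c).

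(e) The heads of $\cR(A)$ have disjoint basins, each with at least two heads of $A$. So $N(\cR(A))\le N(A)/2$. By (c), with probability at least $1/2$ the path from the origin receives two tributaries in $A$ inside $Q(C\ell)$. Then $\cR(A)$ meets this box, and (a) gives the upper bound.
\end{proof}

\begin{lem}[{\bf Bifurcation exceeds two}]\label{lem:growth}
For all networks $A$ and all $g\ge0$,
\[N(A_{1+g})\le C(2+c)^{-g}N(A).\]
\end{lem}
\begin{proof}
Let $F=A_{1+m}$, $L=\ell(F)$, and $y=L/\ell(A)\ge2^{m/2}$. With probability at least $1/8$, the box $Q(L)$ contains a head of $F$. Its path to the boundary of $Q(2L)$ contains $c\sqrt y$ disjoint segments of diameter at least $\sqrt y\,\ell(A)$. By Lem.~\ref{lem:scale}(c) and a union bound, all of them have tributaries in $A$, except with a probability that vanishes as $m\to\infty$. By Lem.~\ref{lem:scale}(d), only a tame number of these tributaries are in $F$, and the others have basins within a tame multiple of $L$ from the origin. Each of the latter contains a head of $A$ that is not upstream of any head of $F$.

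For large $m$, such heads therefore have density at least $c\sqrt y\,N(F)$. Every head of $F$ has at least $2^m$ heads of $A$ upstream. Hence $N(A)\ge(2^m+1)N(A_{1+m})$ for an absolute constant $m$, and we iterate.
\end{proof}

\begin{lem}[{\bf Rare basins}]\label{lem:rare}
Let $M\ge1$.
\begin{itemize}
\item[(a)] Let $j>g$ and $\ell=\ell(A_j)$. The probability that some $v\in A_j\cap Q(M\ell)$ has $r(v)\le C_1^{-g}\ell$ is at most $CM^2C_1^{2g}\exp(-2^g)$.
\item[(b)] Let $F\subset F'$ be networks with $N(F')\le(1+\epsilon)N(F)$. The probability that $\cR(F)$ and $\cR(F')$ differ in $Q(M\ell(F))$ tends to $0$ as $\epsilon\to0$, uniformly in $F,F'$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Such a basin puts $2^g$ heads of $A_{j-g}$ in one of $CM^2C_1^{2g}$ boxes of radius $2\ell(A_{j-g})$. Apply Lem.~\ref{lem:disj}(c).

(b) The basin of a vertex of $\cR(F')\setminus\cR(F)$ contains a vertex $w$ with $c_{F'}(w)\ge2>c_F(w)$. By \eqref{eq:N}, such vertices have density at most $\epsilon N(F)$. Apply (U3).
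\end{proof}

\subsection{Nested basins}
Let $F$ be a network, $\ell_i=\ell(F_i)$, $1\le a<b$, and $m=b-a$. An {\it $F$-chain} is a sequence $v_a,\dots,v_b$ with
\[v_b\in Q(\ell_b),\qquad v_i\in B(v_{i+1}),\qquad v_i\notin F_i.\]
Its {\it steps} are the indices $i\in[a,b)$. The sets $\Delta_i=B(v_{i+1})\setminus B(v_i)$ are disjoint.

\begin{lem}[{\bf Uniform bounds for chains}]\label{lem:chain}
Each of the following holds for all $F$-chains simultaneously, with probability at least $1-Ce^{-m}$.
\begin{itemize}
\item[(a)] $\sum_ir(v_i)/\ell_i\le Cm$.
\item[(b)] $\sum_iH_i^{1/3}\le Cm$. Here $G$ is a given network with $N(G_i)\le2N(F_i)$ for $a\le i<b$, and $H_i$ counts the heads of $G_i$ whose basins lie in $\Delta_i$.
\item[(c)] At most $\kappa m$ of the sets $\Delta_i$ contain a basin of $\cE_i$. Here $\kappa>0$ is given, $M$ and $\theta>0$ are suitable constants depending only on $\kappa$, and each $\cE_i$ is a given translation invariant family that has a basin inside $Q(M\ell_i)$ with probability at most $\theta$.
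\end{itemize}
\end{lem}
\begin{proof}
By Lem.~\ref{lem:scale}(c), we may assume that $B(v_b)\subset Q(Cm\ell_b)$. Let $x$ be the point of $\lfloor\ell_a\rfloor\Z^2$ nearest to $v_a$. It takes at most $C^m$ values.

(a) Fix $x$, and consider the $O(m)$ radii $\rho=2^k\ell_a$ with $k\ge10$ and $\rho\le Cm\ell_b$. If $8\rho\le r(v_i)<16\rho$, then a path in $B(v_i)$ crosses the annulus $\{\rho\le|u-x|\le2\rho\}$. A path is a union of two segments. So the annulus contains a segment of diameter at least $\rho/4$ with no tributary in $F_i$.

Cover the annulus by boundedly many boxes of radius $\rho/16$, and apply Lem.~\ref{lem:scale}(c) in the concentric boxes of radius $\rho/8$. Let $Y_\rho$ be the largest ratio $\rho/\ell_i\ge8$ for which one of the exceptional events for $F_i$ occurs, and let $Y_\rho=8$ if there is none. Since $\ell_{i+1}\ge\sqrt2\,\ell_i$, we get
\[\sum_ir(v_i)/\ell_i\le Cm+C\sum_\rho Y_\rho.\]
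The variable $Y_\rho$ is determined in $\{\rho/2\le|u-x|\le3\rho\}$, and has a uniform exponential tail given the outside of this set. These sets are disjoint when $k$ runs through a residue class modulo $3$. The exponential Markov inequality gives $\PP(\sum_\rho Y_\rho>tm)\le C^me^{-ctm}$. A large constant $t$ absorbs the union over $x$.

(b) By (a), we have $B(v_{i+1})\subset Q(x,y_i\ell_i)$ for positive integers $y_i$ with $\sum y_i\le Cm$. There are at most $C^m$ choices of $x$ and $(y_i)$; fix one. Give weight $y_i^{-2}$ to each head of $G_i$ in $Q(x,y_i\ell_i)$. The expected total weight is at most $18m$. Let $\Xi$ be the sum, over all sets of these heads with pairwise separated basins, of the product of the weights. By Lem.~\ref{lem:disj}(a), $\E\,\Xi\le e^{18m}$.

The heads counted by the $H_i$ have disjoint basins. By Lem.~\ref{lem:disj}(b), a separated class carries a quarter of their weight. Summing over the subsets of this class gives $\Xi\ge\exp(\frac18\sum H_iy_i^{-2})$. By Markov's inequality and a union bound, $\sum H_iy_i^{-2}\le Cm$ with the required probability. Finally, $H_i^{1/3}\le H_iy_i^{-2}+y_i$.

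(c) Choose $M$ so that, by (a), $B(v_{i+1})\subset Q(x,M\ell_i)$ for all but $\kappa m/2$ steps. If the claim fails, there is a set of at least $\kappa m/8$ steps with pairwise separated minimal basins of $\cE_i$ in the boxes $Q(x,M\ell_i)$. By Lem.~\ref{lem:disj}, this has probability at most $C^m2^m(14\theta)^{\kappa m/8}$. This is at most $e^{-m}$ for small $\theta$.
\end{proof}

\begin{cor}[{\bf Coarse comparison}]\label{cor:coarse}
There are absolute constants $M_*,C_0,m_0$ with the following property. Let $F,G$ be networks with $N(G_i)\le N(F_i)/M_*$ for at least $m/8$ of the orders $i\in[a,b)$. Then $G_b\setminus F_b$ meets $Q(\ell(F_b))$ with probability at most $Ce^{-m}$. If $m\ge m_0$, then $N(G_b)\le C_0N(F_b)$.
\end{cor}
\begin{proof}
If $v_{i+1}\in G_{i+1}\setminus F_{i+1}$, some vertex of $B(v_{i+1})$ has two children in $G_i$, and one of them, $v_i$, is not in $F_i$. So a vertex of $(G_b\setminus F_b)\cap Q(\ell_b)$ starts an $F$-chain in which every $\Delta_i$ contains a basin of $G_i$. At the orders in the hypothesis, $Q(M\ell_i)$ contains such a basin with probability at most $9M^2/M_*$. Lemma~\ref{lem:chain}(c) with $\kappa=1/10$ gives the first claim.

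If $N(G_b)/N(F_b)$ exceeds a large constant, Lem.~\ref{lem:scale}(a,b) gives a box inside $Q(\ell_b)$ that meets $G_b$ and misses $F_b$ with probability at least $1/2$. For large $m$ this contradicts the first claim.
\end{proof}

\subsection{Resampling a basin}
Here we show that a typical shape can be filled so as to have prescribed orders. We start with two consequences of Wilson's algorithm. The second is a version of Schramm's finiteness argument \cite{Schramm}.

\begin{lem}[{\bf Forcing paths}]\label{lem:force}
\begin{itemize}
\item[(a)] Let $\delta>0$, and let $\sf T$ be a finite tree in the plane with polygonal edges and degrees $1$ or $3$. Let $\ell$ be large, and consider the UST of any graph that is flat on the $\delta\ell$-neighborhood of $\ell\sf T$. With probability at least $c({\sf T},\delta)>0$, the subtree spanned by the lattice points nearest to the leaves of $\ell\sf T$ has the combinatorial type of $\sf T$, and each of its arcs is within Hausdorff distance $\delta\ell$ of the corresponding edge of $\ell\sf T$.
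\item[(b)] In a graph that is flat on $Q(z,2L)$, condition the UST to contain a lattice tree $\Gamma$ that comes within $\gamma L$ of every point of $Q(z,2L)$. With probability tending to $1$ as $\gamma\to0$, uniformly in $L\ge1/\gamma$, every vertex of $Q(z,L)$ is joined to $\Gamma$ inside $Q(z,2L)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) First let $\sf T$ be an arc, with lattice ends $u,w$, and let $\rho$ be a small multiple of $\ell$. Let $\sigma$ range over the simple paths from $w$ stopped at the boundary of $Q(w,\rho)$. The tree path from $w$ to $u$ begins with exactly one such $\sigma$. Wilson's algorithm rooted at $\sigma$ therefore gives
\be\label{eq:tip}
1=\sum_\sigma\PP(\sigma\text{ is present})\,\PP(\text{the walk from $u$ first hits $\sigma$ at its tip}).
\ee
Decompose the walk at its last visit to the boundary of $Q(w,2\rho)$. The second factor becomes $\sum_yG_\sigma(u,y)h_\sigma(y)$, where $G_\sigma$ is the Green function of the walk killed on $\sigma$, and $h_\sigma(y)$ accounts for the final part inside $Q(w,2\rho)$.

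We have $G_\sigma(u,y)\le C$. Indeed, a walk that enters $Q(y,\rho/4)$ makes a bounded expected number of visits to $y$ before leaving $Q(y,\rho/2)$, and then has probability at least $c$ of hitting $\sigma$ before entering again. On the other hand, consider the walks that follow the arc up to time change within $C\rho$, avoid $Q(w,\rho)$, enter $Q(y,\rho/4)$, and then stay in $Q(y,\rho/2)$. By Donsker's theorem and the Green function estimate in a box, they contribute at least $c$ to $G_\sigma(u,y)$. So such walks carry a fixed fraction of each term of \eqref{eq:tip}. Their loop erasures also follow the arc.

For a general $\sf T$, start with the arc between two leaves and add the other leaves one at a time. With probability at least $c$, the next walk follows its arc and then circles the branch point. It therefore hits the existing tree near that point, provided the earlier tolerances were small enough.

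(b) Run Wilson's algorithm rooted at $\Gamma$. At stage $k\ge1$, start walks from a grid of mesh about $\gamma2^{-k}L$ in $Q(z,(1+2^{-k/2})L)$, and stop once the mesh is $1$. The tree from the previous stage is dense at a comparable mesh in a larger box. So a walk hits it with probability at least $c$ each time it moves a distance $C\gamma2^{-k}L$ there. The probability that some walk leaves the box of the previous stage is at most $\sum_kC\gamma^{-2}4^k\exp(-c2^{k/2}/\gamma)$, which tends to $0$.
\end{proof}

The subtree spanned by given vertices equals $\Gamma$ exactly when the edges of $\Gamma$ are present. Thus (U2) and part (b) apply after conditioning on the subtree in part (a).

\begin{lem}[{\bf Lowering the order}]\label{lem:lower}
For all $\epsilon>0$ and $M\ge1$ there are $j_0,\ell_0$, and $c>0$ with the following property. Let $A,A'$ be admissible, $j\ge j_0$, and $\ell_0\le\ell\le M\min\{\ell(A_j),\ell(A'_j)\}$. With probability at least $1-\epsilon$, every shape $S$ occurring inside $Q(M\ell)$ satisfies
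\[\PP_S(\text{the outlet is not in }A_j\cup A'_j)\ge c.\]
\end{lem}
\begin{proof}
Let $g>8$ be large, $j_0>2g$, and $\rho=C_1^{-2g}\ell/M$. For a basin with shape $S$ and outlet $o$, put $W=\{z\in S:r(z)>\rho\}$. Let $W^\circ$ consist of the vertices of $W$ whose path to $o$ is not contained in $Q(o,\rho)$. Call the basin {\it nice} if:
\begin{itemize}
\item[(i)] all vertices of $S\setminus W$ have order at most $j-g$ in $A$ and in $A'$;
\item[(ii)] every box of radius $2\rho$ contains at most $2^{g/4}$ vertices of $W$ with disjoint basins;
\item[(iii)] $Q(z,\beta\ell)\subset S$ for all $z\in W^\circ$.
\end{itemize}
For large $g$, and then small $\beta<\rho/\ell$, all basins inside $Q(M\ell)$ are nice with probability at least $1-\epsilon/2$. For (i), use Lem.~\ref{lem:rare}(a). For (ii), Lem.~\ref{lem:disj}(c) and (U3) bound the probability of failure by $C^g\exp(-c2^{g/4})$. For (iii), (U4) joins $Q(z,\beta\ell)$ to $z$ inside $Q(z,\rho/4)$, and such paths cannot reach $o$. By Lem.~\ref{lem:disj}(d), it remains to treat a shape with $\PP_S(\text{nice})\ge1/2$.

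Take the squares of a fixed grid of mesh $\beta\ell/10$ whose threefold enlargements have all their lattice points in $S$. Let $\Omega$ be the interior of their union. In a nice basin, $W^\circ$ has at most $2^{g/4}$ components, since their roots have disjoint basins and lie in $Q(o,2\rho)$. By (iii), the $\beta\ell/2$-neighborhood of $W^\circ$ is covered by at most $2^{g/4}$ components of $\Omega$. There are boundedly many possible lists of such components. So we can fix a list for which the event
\[E=\{\text{the basin is nice, and the list covers this neighborhood}\}\]
has $\PP_S(E)\ge c_1>0$.

In each listed component, choose a simple polygonal arc that is sufficiently dense in it. After scaling by $\ell$, only finitely many arcs are needed for all $S$. Apply Lem.~\ref{lem:force}(a) to the arcs in turn. With probability at least $c_2>0$, the tree paths between their ends all follow them. Condition on these paths and call the resulting tree $t'$. By Lem.~\ref{lem:force}(b), if the arcs are dense enough, the following holds with conditional probability at least $1-c_1/2$:
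\begin{itemize}
\item[(iv)] every vertex $u$ whose $\beta\ell/4$-neighborhood lies in a listed component is joined by $t'$ to a forced path inside $Q(u,\beta\ell/10)$.
\end{itemize}
By (U2), we can couple $t'$ with a tree $t$ of law $\PP_S$, with the same marks, so that every edge of $t'$ off the forced paths belongs to $t$. With probability at least $c_1/2$, both $t\in E$ and (iv) hold. Assume this, and let $W,W^\circ$ refer to $t$.

Let $\Sigma$ be the subtree of $t'$ spanned by $o$ and the forced paths. A tree $T$ hanging from $\Sigma$ is a subtree of $t$. If $T$ contains some $z\in W^\circ$, then $T\subset Q(z,\beta\ell/4)$. Otherwise it would contain a vertex $u$ with $\beta\ell/5<|u-z|\le\beta\ell/4$, and by (iv) its point of attachment would be within $\beta\ell/10$ of both $u$ and $z$. If $T$ misses $W^\circ$, then $T\cap W\subset Q(o,\rho)$.

In either case, (ii) shows that $T\cap W$ has at most $2^{g/4}$ leaves in the orientation of $t$. By (i) and (O), the order of $T$ is at most $j-3g/4+2$ with any root. The tree $\Sigma$ has at most $2^{1+g/4}$ leaves. By (O) again, $t'$ has order at most $j-g/2+4<j$ in both networks.
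\end{proof}

We now compare an admissible network $A$ with two Bernoulli networks $Z=Z^q\subset Z'=Z^{q'}$. They are {\it $\epsilon$-close up to order $b$} if $N(Z'_k)\le(1+\epsilon)N(Z_k)$ for all $k\le b$. Fix $\eta\in(0,1)$ and $M_0>1$. An order $j$ is
\[\text{\it low\ \ if }\ \frac1{M_0}\le\frac{N(A_j)}{N(Z_j)}\le1-\eta,\qquad\text{\it high\ \ if }\ 1+\eta\le\frac{N(A_j)}{N(Z_j)}\le M_0.\]
We treat the two cases in parallel. A vertex $v$ is {\it $k$-deviant} if $\ord_Z(v)=\ord_{Z'}(v)=k$, while $\ord_A(v)<k$ in the low case, or $\ord_A(v)>k$ in the high case.

\begin{lem}[{\bf Planting a disagreement}]\label{lem:plant}
Given $\eta,M_0,M,\theta$, there are $g,j_0,\ell_0$ and $\epsilon_0,c_0>0$ with the following property. Let $j\ge j_0$ be low or high, $i=j+g$, and $\ell(Z_j)\ge\ell_0$. Let $Z,Z'$ be $\epsilon_0$-close up to order $i$. Call a shape $S$ {\rm flexible} if
\[\PP_S(\text{the outlet is $i$-deviant})\ge c_0.\]
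Then, with probability at least $1-\theta$, every basin of $Z'_i$ inside $Q(M\ell(Z_i))$ has a flexible shape.
\end{lem}
\begin{proof}
Write $\ell_k=\ell(Z_k)$.

\smallskip\noindent{\it Step 1: deviant vertices exist near order $j$.} In the low case,
\[\sum_{v\in Q(\ell_j)}\big[(c_{Z_j}(v)-1)_+-(c_{A_j}(v)-1)_+\big]\]
is tame and has mean at least $\eta$. It can be positive only if $Z_j\setminus A_j$ meets $Q(2\ell_j)$, so this event has probability at least $c$. A head of $Z_j$ upstream of such a vertex has $Z$-order $j$ and smaller $A$-order. By (U3), it lies in $Q(C\ell_j)$ except with small probability.

In the high case, the same argument shows that $A_j\setminus Z_j$ meets $Q(2\ell_j)$ with probability at least $c$. Except with small probability, such a vertex has radius at least $\delta\ell_j$ for a small $\delta$, by Lem.~\ref{lem:rare}(a). It then lies in $Z_{j-g'}$ for a large constant $g'$, by Lem.~\ref{lem:scale}(c).

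In both cases, Lem.~\ref{lem:rare}(b) shows that the $Z$- and $Z'$-orders of the vertex agree except with small probability. So for some $j'\in[j-g',j]$, the box $Q(C\ell_j)$ contains a $j'$-deviant vertex with probability at least $c$. Let $D$ be the network of vertices whose basins contain a $j'$-deviant vertex. Its heads are $j'$-deviant, and $\ell(D)\le C\ell_j$ by Lem.~\ref{lem:scale}(a). These constants do not depend on $g$.

\smallskip\noindent{\it Step 2: joining them in a binary pattern.} By Lem.~\ref{lem:rare}(a) and (U4), there is $\beta>0$, independent of $g$, such that with probability at least $1-\theta/2$ every basin of $Z'_i$ in $Q(M\ell_i)$ contains a box of radius $\beta\ell_i$. Here (U4) is applied halfway along the segment from the farthest vertex to the outlet. Let $S$ be a shape that contains such a box, $s$ its outlet, and $n=i-j'$.

Place $2^{n+1}$ smaller boxes of radius $c\beta2^{-n/2}\ell_i$ in this box, surrounded by disjoint annular collars. By Lem.~\ref{lem:growth}, their radius is at least $c(1+c)^g\ell(D)$. Fix $g$ so large that, by Lem.~\ref{lem:scale}(b), they all contain basins of $D$ with probability at least $3/4$, whatever the configuration outside them.

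Draw an unrooted perfect binary tree with $2^{n+1}$ leaves that avoids the small boxes. Let each leaf edge spiral densely through its own collar, which no other edge enters. Force this tree by Lem.~\ref{lem:force}(a). If the spirals are dense enough, Lem.~\ref{lem:force}(b) gives conditional probability at least $3/4$ that all vertices on the middle contour of each collar are joined to its spiral inside the collar. Then each small box is attached to its own leaf edge. Wherever the path from $s$ meets the resulting tree, one of the two halves of the tree lies upstream. Thus
\[\PP_S(s\in D_{n+1})\ge c_2>0.\]

\smallskip\noindent{\it Step 3: clearing the other tributaries.} Put $F=A_{j'-1}\cup Z'_{j'-1}$. Call a basin {\it clearable} if:
\begin{itemize}
\item every sub-basin has a shape $S'$ with $\PP_{S'}(\text{outlet}\notin F)\ge c_3$;
\item no sub-basin of radius at most $\delta\ell_i$ has its outlet in $F$;
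\item at most $n_0$ disjoint sub-basins have larger radius.
\end{itemize}
By Lems.~\ref{lem:lower}, \ref{lem:rare}(a), \ref{lem:disj}(c) and (U3), we can choose $c_3,\delta,n_0,j_0,\ell_0$ so that all basins in $Q(M\ell_i)$ are clearable with probability at least $1-c_2\theta/4$. By Lem.~\ref{lem:disj}(d), at the cost of probability $\theta/2$ we may assume that $\PP_S(\text{clearable})\ge1-c_2/2$.

For a set ${\bf z}$ of $2^n$ vertices, let $E_{\bf z}$ be the event that they are heads of $D$ whose paths to $s$ merge in a perfect binary pattern. The union of these events is $\{s\in D_{n+1}\}$. Let $E^*_{\bf z}$ require in addition that no tributary of the union of these paths is in $F$. Condition on the paths, the basins of ${\bf z}$, the shapes of all tributary basins, and the insides of those of radius at most $\delta\ell_i$. By (U1),
\[\PP_S(E^*_{\bf z})\ge c_3^{n_0}\,\PP_S(E_{\bf z}\cap\{\text{clearable}\}).\]
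On $E^*_{\bf z}$, the set ${\bf z}$ consists of all heads of $D$ in $S$. So the events $E^*_{\bf z}$ are disjoint, and their union has probability at least $c_0=c_3^{n_0}c_2/2$.

On $E^*_{\bf z}$ the tributaries have order at most $j'-2$ in all three networks. Hence $s$ has order $j'+n=i$ in $Z$ and in $Z'$. Its $A$-order is at most $i-1$ in the low case and at least $i+1$ in the high case.
\end{proof}

\subsection{Ladders}
\begin{Def}[{\bf Ladder}]
A {\rm ladder} for $Z\subset Z'$ on $[a,b]$ consists of vertices $v_i\in Z'_i\setminus Z_i$ $(a\le i\le b)$ and $s_i\in Z'_i$ $(a\le i<b)$. The vertices $v_i,s_i$ are distinct children of a vertex of $B(v_{i+1})$, and the top $v_b=v_{b-1}^+$ lies in $Q(\ell(Z_b))$.
\end{Def}

\begin{prop}[{\bf Fine comparison}]\label{prop:ladder}
Given $\eta,M_0$, there are $\epsilon,c>0$ and $C,j_0,\ell_0$ with the following property. Let $A$ be admissible, $a\ge j_0$, $m=b-a$, and $\ell(Z_a)\ge\ell_0$. Let $Z,Z'$ be $\epsilon$-close up to order $b$.
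\begin{itemize}
\item[(a)] If at least $m/5$ orders in $[a,b)$ are low, a ladder with $s_i\in A_i$ for all $i$ exists with probability at most $Ce^{-cm}$.
\item[(b)] If at least $m/5$ orders in $[a,b)$ are high, a ladder with $s_i\notin A_{i+1}$ for all $i$ exists with probability at most $Ce^{-cm}$.
\end{itemize}
\end{prop}
\begin{proof}
A ladder is a $Z$-chain. Take $M,\theta$ from Lem.~\ref{lem:chain}(c) for the fraction $1/20$, and then $g,c_0,\epsilon_0,j_0,\ell_0$ from Lem.~\ref{lem:plant}. We may assume that $m\ge20g$. A constant $\kappa<1/20$ is chosen below in terms of $c_0$.

Call step $i$ {\it regular} if the segment from $v_i$ to $v_{i+1}$ has no tributary in
\[(Z'_i\setminus Z_i)\cup(Z'_{i+1}\setminus Z_{i+1}).\]
At a regular step, $\ord_Z(s_i)=\ord_{Z'}(s_i)=i$. Call a regular step {\it active} if $i-g\in[a,b)$ is low in case (a), or high in case (b), and the shape of $B(s_i)$ is flexible. Let $H_i\ge1$ be the number of heads of $Z'_i$ in $\Delta_i$. Since $v_i\in Z'_i$, their basins lie in $\Delta_i$. Call the ladder {\it typical} if
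\[\#\{\text{irregular steps}\}\le\kappa m,\qquad\sum_{i\text{ irregular}}H_i^{1/3}\le Cm,\qquad\#\{\text{active steps}\}\ge m/20,\]
with $C$ from Lem.~\ref{lem:chain}(b).

For small $\epsilon$, all ladders are typical with probability at least $1-Ce^{-m}$. The first condition follows from Lems.~\ref{lem:chain}(c) and \ref{lem:rare}(b), and the second from Lem.~\ref{lem:chain}(b). For the third, there are at least $m/5-g$ candidate steps. At most $\kappa m$ are irregular, and by Lems.~\ref{lem:chain}(c) and \ref{lem:plant} at most $m/20$ have inflexible shapes.

\smallskip\noindent{\it There are few typical ladders.} Fix $v_{i+1}$. A regular step from it is unique. Indeed, $v_{i+1}\notin Z_{i+1}$, so $Z_i\cap B(v_{i+1})$ is a single segment. It contains $s_i$, and $v_i$ is its unique most downstream tributary in $Z'_i$.

Next consider the steps with $H_i=y$. All candidates for $v_i$ have the same number $h\ge1$ of heads of $Z'_i$ upstream, out of $h+y$ in $B(v_{i+1})$. Their basins are disjoint: if one candidate were upstream of another, its sibling would add a head. So there are at most $1+y$ choices of $v_i$, and at most two of $s_i$ for each. Since $\sum_y2(1+y)y^{-3}<6$, the ladders with a given top satisfy
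\[\sum_{\text{ladders}}\ \prod_{i\text{ irregular}}\kappa H_i^{-3}\le(1+6\kappa)^m.\]
By the inequality of arithmetic and geometric means, the product is at least $\kappa^{\kappa m}(C/\kappa)^{-9\kappa m}$ for a typical ladder. A top has two children in $Z'_{b-1}$, so by \eqref{eq:N} the expected number of tops is bounded. Therefore
\be\label{eq:count}
\E\,\#\{\text{typical ladders}\}\le C\exp\big(C\kappa\log(1/\kappa)\,m\big),
\ee
with an absolute constant $C$.

\smallskip\noindent{\it Each is unlikely to fit $A$.} Fix vertices $(v_i,s_i)$, a set $I$ of steps, and disjoint shapes $S_i$ for $i\in I$. Condition on $B(s_i)$ having shape $S_i$ for $i\in I$, and on everything outside these shapes. The $Z$- and $Z'$-orders outside depend on the insides only through the orders of the $s_i$. Consider the event that the fixed vertices form a typical ladder whose set of active steps is $I$. Under the conditioning, it is either empty or equal to
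\[\{\ord_Z(s_i)=\ord_{Z'}(s_i)=i\ \text{ for all }i\in I\}.\]
Given this event, the insides are still independent by (U1), and each $s_i$ is $i$-deviant with probability at least $c_0$. One deviant $s_i$ violates the condition on $A$.

So the expected number of typical ladders that satisfy the condition on $A$ is at most $(1-c_0)^{m/20}$ times the right side of \eqref{eq:count}. Choose $\kappa$ with $C\kappa\log(1/\kappa)<c_0/40$, and then choose $\epsilon$.
\end{proof}

\subsection{Approximation by Bernoulli networks}
For a network $F$, let $f_F(v)$ vanish unless $v$ is the outlet of a stream, and at outlets let it be one of the following:
\begin{itemize}
\item the indicator that the stream has a given order, or a given tree, or that $v$ and $v^+$ have given orders (we then put $d=0$);
\item the length of the stream if its order is $1$, and zero otherwise ($d=5/4$);
\item $|B(v)|$ if the order is $1$, and zero otherwise ($d=2$).
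\end{itemize}
We call $\Theta(F)=\ell(F)^{2-d}\,\E f_F(0)$ a {\it stream statistic}. When $L$ is comparable to $\ell(F)$, the sum
\be\label{eq:X}
X(F,L)=L^{-d}\sum_{v\in Q(L)}f_F(v)
\ee
is tame. This follows from Lem.~\ref{lem:scale}(d,e) and (U5), since the parent of an outlet has two children in $F$, and a stream of order $1$ lies in the basin of a vertex outside $\cR(F)$. Note also that $f_F(v)$ is determined by $\cU$ and $F\cap B(v^+)$.

\begin{lem}[{\bf Sparse sources}]\label{lem:Bern}
For every $n$, the limit $\nu_n=\lim_{p\to0}N(Z^p_n)/p$ exists in $(0,\infty)$, and every stream statistic $\Theta(Z_n^p)$ converges as $p\to0$.
\end{lem}
\begin{proof}
Let $L=p^{-1/2}$, and call the vertices with mark at most $p$ sources. Since $N(Z^p)\le p$, Lem.~\ref{lem:scale}(a,e) shows that $\ell(Z_n^p)$ is comparable to $L$ for fixed $n$. By (U3), with probability close to $1$ for large $K$, the sum $X(Z^p_n,L)$ can be computed from the sources in $Q(KL)$ alone. After scaling, these converge to a Poisson process.

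Orders and trees of streams depend only on the combinatorial type of the subtree spanned by these sources. Stream lengths are sums of its edge lengths, and outlets are adjacent to its branch points. By translation invariance, no limiting branch point lies on the boundary of the unit box. So (U6) and tameness give convergence of $\E X(Z^p_n,L)$ when $d<2$. For areas, write $|B(v)|=\sum_u{\bf 1}_{\{u\in B(v)\}}$ and apply (U6) with one more uniform vertex $u$. Counting streams of order $1$ gives $\nu_n$, and the other claims follow.
\end{proof}

\begin{thm}[{\bf Loss of memory under pruning}]\label{thm:approx}
For every $\delta>0$ there is $n$ with the following property. For every admissible $A$ with $N(A)$ small enough, there is $p$ such that
\[\PP\big(A_n=Z_n^p\ \text{ in }\ Q(\ell(A_n)/\delta)\big)\ge1-\delta.\]
The ratio $N(Z_n^p)/N(A_n)$ is bounded above and below by absolute positive constants, and $p\to0$ as $N(A)\to0$.
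\end{thm}
\begin{proof}
Put $p_i=N(A_i)/\nu_i$ and $\ell=\ell(A_n)$. The integer $n$ is fixed below, and $N(A)$ is taken small last. By Lem.~\ref{lem:Bern},
\be\label{eq:phase}
N(A_i)/N(Z_i^q)=(1+o(1))\,p_i/q\qquad\text{as }N(A)\to0,
\ee
for $i\le n$ and $q$ within a bounded factor of $p_n$. All the scales involved tend to infinity.

\smallskip\noindent{\it Step 1: most $p_i$ are comparable to $p_n$.} Use the last claim of Cor.~\ref{cor:coarse}, in contrapositive form and with $b=n$, for $(F,G)=(Z^{p_n/(2C_0)},A)$ and for $(F,G)=(A,Z^{2C_0p_n})$. With $M_1=4C_0M_*$, it shows that whenever $n-a\ge m_0$, at most a quarter of the orders $i\in[a,n)$ have $p_i/p_n\notin[1/M_1,M_1]$.

\smallskip\noindent{\it Step 2: choice of $p$.} Fix a small $\eta>0$. Apply Prop.~\ref{prop:ladder} with $\eta/3$ and $M_0=20M_*M_1^2$ to get $\epsilon<1$ and $j_0$. Put $\lambda=1+\epsilon/2$, and choose $J$ with $2M_*\le\lambda^J\le4M_*$. Divide $[j_0,n)$, starting from the top, into $2J+1$ consecutive blocks $[a_h,b_h)$ of lengths $m_h$. Thus $n-b_h=m_1+\dots+m_{h-1}$. The lengths, and hence $n$, are chosen in Step 4, subject to $m_h\ge\max\{m_0,9(n-b_h)\}$.

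Take a median of the $p_i$ in each block, and let $p$ be the median of these medians. By Step 1, at most $5m_h/18$ orders of block $h$ have $p_i/p_n\notin[1/M_1,M_1]$. Hence $p/p_n\in[1/M_1,M_1]$. Moreover, on each side of its median a block has more than $m_h/5$ orders with $p_i/p_n$ in this range. We claim that, with high probability,
\be\label{eq:sandwich}
Z_n^{p/(1+\eta)}\subset A_n\subset Z_n^{p(1+\eta)}\qquad\text{in }Q(\ell/\delta).
\ee

\smallskip\noindent{\it Step 3: a violation produces a ladder.} Define $\tau_i(v)=\min\{q:v\in Z_i^q\}$, with $\min\emptyset=\infty$. These thresholds play a role similar to the real-valued orders of Khanfir \cite{Kh2}. They satisfy
\be\label{eq:tau}
\tau_{i+1}(v)=\min_{u,u'}\max\{\tau_i(u),\tau_i(u')\},
\ee
where $u,u'$ range over distinct children of a common vertex of $B(v)$.

Put $q_w=p(1+\eta)\lambda^w$ for $0\le w\le J$, and suppose that $v_n\in A_n\setminus Z_n^{q_0}$. Given $v_{i+1}\in A_{i+1}$, choose two children $v_i,s_i\in A_i$ of a vertex of $B(v_{i+1})$, labeled so that $\tau_i(s_i)\le\tau_i(v_i)$. By \eqref{eq:tau}, $\tau_i(v_i)\ge\tau_{i+1}(v_{i+1})$. So as $i$ decreases, $\tau_i(v_i)$ moves monotonically through the windows
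\[(q_0,q_1],\ \dots,\ (q_{J-1},q_J],\ (q_J,\infty],\]
and changes window at most $J$ times. At least $J+1$ blocks have median at most $p$. For one of them, the window is the same for all $a_h\le i\le b_h$. There are two cases.
\begin{itemize}
\item The window is $(q_w,q_{w+1}]$. Replace $v_{b_h}$ by $v_{b_h-1}^+$. Up to translation, we get a ladder for $Z^{q_w}\subset Z^{q_{w+1}}$ with $s_i\in A_i$. By \eqref{eq:phase} and Step 2, the hypotheses of Prop.~\ref{prop:ladder}(a) hold.
\item The window is $(q_J,\infty]$. Then $v_{b_h}\in A_{b_h}\setminus Z^{q_J}_{b_h}$, and Cor.~\ref{cor:coarse} applies to this block with $F=Z^{q_J}$ and $G=A$.
\end{itemize}

For the other inclusion, put $\bar q_w=p(1+\eta)^{-1}\lambda^{-w}$ and suppose that $v_n\in Z_n^{\bar q_0}\setminus A_n$. Given $v_{i+1}\notin A_{i+1}$, choose a minimizing pair in \eqref{eq:tau}. One of its members, $v_i$, is not in $A_i$, and the other, $s_i$, is not in $A_{i+1}$. Both have $\tau_i\le\tau_{i+1}(v_{i+1})$. So $\tau_i(v_i)$ moves monotonically through the windows $(\bar q_{w+1},\bar q_w]$ and $(0,\bar q_J]$. It stays in one window throughout some block with median at least $p$. There we apply either Prop.~\ref{prop:ladder}(b) to $Z^{\bar q_{w+1}}\subset Z^{\bar q_w}$, or Cor.~\ref{cor:coarse} with $F=A$ and $G=Z^{\bar q_J}$.

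\smallskip\noindent{\it Step 4: union bound.} By (U3), with probability at least $1-\delta/4$ all basins of vertices of $Q(\ell/\delta)$ lie in $Q(K\ell/\delta)$. At order $b_h$, every network in Step 3 has scale at least $cC_1^{-(n-b_h)}\ell$. Covering $Q(K\ell/\delta)$ by boxes of that radius, we see that \eqref{eq:sandwich} fails with probability at most
\[\frac\delta4+C(J+1)(K/\delta)^2\sum_{h=1}^{2J+1}C_1^{2(m_1+\dots+m_{h-1})}e^{-cm_h}.\]
The constants do not depend on the $m_h$. Choosing $m_1,m_2,\dots$ successively large makes this at most $\delta/2$.

Finally, by Lem.~\ref{lem:rare}(b), the two outer networks in \eqref{eq:sandwich} agree in $Q(\ell/\delta)$ with probability at least $1-\delta/2$, if $\eta$ is small in terms of $\delta$ alone.
\end{proof}

\begin{cor}[{\bf Convergence of stream statistics}]\label{cor:stat}
For every stream statistic $\Theta$, the finite limit $\lim_{k\to\infty}\Theta(A_k)$ exists and is the same for all threshold networks $A$.
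\end{cor}
\begin{proof}
Fix $\delta$ and apply Thm.~\ref{thm:approx} to $A_{k-n+1}$ for large $k$, obtaining $p=p(k)\to0$. Let $L=\ell(A_k)$. By (U3), the sums $X(A_k,L)$ and $X(Z_n^p,L)$ of \eqref{eq:X} agree with a probability that tends to $1$ as $\delta\to0$. They are tame, uniformly in $n$ and $k$, so their means are close. This applies in particular to the number of streams of order $1$, so $\ell(Z_n^p)/\ell(A_k)$ is close to $1$. Hence
\[\limsup_{k\to\infty}\Big|\Theta(A_k)-\lim_{p\to0}\Theta(Z_n^p)\Big|\longrightarrow0\qquad\text{as }\delta\to0.\]
The inner limit exists by Lem.~\ref{lem:Bern} and does not depend on $A$.
\end{proof}

\subsection{Horton laws, Tokunaga coefficients, and the attractor}
\begin{thm}[{\bf Horton laws}]\label{thm:Horton}
There are constants $R\in(2,\infty)$ and $c_L,c_V\in(0,\infty)$ such that for every threshold network, as $k\to\infty$,
\[N_k/N_{k+1}\to R,\qquad L_k\sim c_LN_k^{-5/8},\qquad V_k\sim c_VN_k^{-1}.\]
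In particular, $L_{k+1}/L_k\to R^{5/8}$ and $V_{k+1}/V_k\to R$.
\end{thm}
\begin{proof}
The quantities $N_{k+1}/N_k$, $L_kN_k^{5/8}$, and $V_kN_k$ are stream statistics of $A_k$, so they converge by Cor.~\ref{cor:stat}. Lemmas~\ref{lem:scale}(e) and \ref{lem:growth} give $2<R<\infty$.

It remains to show that $c_L,c_V>0$. Write $\ell_k=\ell(A_k)$. By Lem.~\ref{lem:scale}, for large constants $K$ and $g$, with probability at least $1/2$ the network $A_k$ meets $Q(K\ell_k)$ and $A_{k+g}$ misses $Q(2K\ell_k)$. Then $A_k\setminus A_{k+g}$ contains a segment crossing the annulus between these boxes. By (U5) and (U4), except with probability $1/4$, it has length at least $c\ell_k^{5/4}$ and drains a box of radius $c\ell_k$ centered on it. Translation invariance gives
\[\sum_{i=k}^{k+g-1}N_iL_i\ge c\,\ell_k^{-3/4},\qquad\sum_{i=k}^{k+g-1}N_iV_i\ge c.\]
Hence neither limit is zero.
\end{proof}

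\begin{thm}[{\bf Toeplitz property}]\label{thm:Tok}
The limits $T_k=\lim_{i\to\infty}T_{i,i+k}$ exist and are the same for all threshold networks. They satisfy
\[\frac2R+\sum_{k\ge1}T_kR^{-k}=1,\qquad\lim_{k\to\infty}(T_1+\dots+T_k)^{1/k}=R^{5/8}.\]
\end{thm}
\begin{proof}
The quantity $(T_{i,i+k}+2\delta_{k,1})N_{i+k}/N_i$ is a stream statistic of $A_i$, so $T_k$ exists. It is the proportion of streams of order $i$ that end in a stream of order $i+k$, and so its sum over $k$ is $1$. The tail of this sum is small uniformly in $i$. Indeed, the number of outlets of $A_i$ in $Q(\ell_i)$ is tame, while by Lem.~\ref{lem:scale}(a) the network $A_{i+k}$ is unlikely to meet $Q(2\ell_i)$ for large $k$. This proves the first identity.

For the second, fix $\delta>0$ and put $y=\ell_{i+k}/\ell_i$ and $\rho=\lceil y^\delta\ell_i\rceil$. By Lem.~\ref{lem:scale}(c,d), (U5), and a union bound, the following hold outside an event whose probability decays faster than every power of $y$.
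\begin{itemize}
\item The streams of order $i+k$ with outlets in $Q(\ell_{i+k})$ lie in $Q(y\ell_{i+k})$.
\item In that box, every segment of $A_i$ of diameter at most $\rho$ has length at most $y^{3\delta}\ell_i^{5/4}$ and at most $y^{3\delta}$ tributaries in $A_i$.
\item Every such segment of diameter $\rho$ has length at least $\ell_i^{5/4}$ and at least one tributary in $A_i$.
\end{itemize}
Cut each stream into segments of diameter $\rho$ and a remainder. Up to the contribution of the remainder, its number of tributaries in $A_i$ is within a factor $y^{3\delta}$ of its length divided by $\ell_i^{5/4}$. The exceptional event contributes negligibly to the means, since the counts are bounded by tame variables times powers of $y$. Now let $i\to\infty$, so that $y\to R^{k/2}$ and $L_{i+k}/\ell_i^{5/4}\to c_LR^{5k/8}$. For large $k$ we obtain $2+T_1+\dots+T_k=R^{(5/8+O(\delta))k}$, and $\delta$ is arbitrary.
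\end{proof}

\begin{thm}[{\bf Attraction property}]\label{thm:attr}
There is a probability measure $\mu^*$ on finite planted binary trees with the following property. For any threshold network $A$, let $\mu_1=\mu_A$ and $\mu_{k+1}(T)=(\cR_*\mu_k)(T\mid T\ne\phi)$. Then $\mu_k\to\mu^*$ in total variation. The measure $\mu^*$ is Horton prune-invariant, has order distribution $\mu^*(\ord=h)=(R-1)R^{-h}$, and is not a Galton-Watson measure.
\end{thm}
\begin{proof}
By \eqref{eq:push}, $\mu_k=\mu_{A_k}$. Since $N_{j+1}\le N_j/2$, dominated convergence gives
\[\mu_k(\ord=h)=\frac{N_{k+h-1}}{\sum_{j\ge k}N_j}\longrightarrow(R-1)R^{-h}.\]
By Cor.~\ref{cor:stat}, $\mu_k(T)$ converges for every $T$ to a limit $\mu^*(T)$ that does not depend on $A$. By the proof of that corollary and (U6), the limit vanishes for non-binary $T$. For fixed $h$, Lem.~\ref{lem:scale}(d,e) shows that the total number of leaves in the trees of order $h$ of $A_k$ with outlets in $Q(\ell_k)$ is tame. So $(\mu_k)$ is tight and converges in total variation.

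Passing to the limit in the recursion gives prune invariance. The only prune-invariant binary Galton-Watson measure is the critical one \cite{BWW}. Its order distribution is $2^{-h}$, whereas $R>2$.
\end{proof}

\section{Discussion}
The proof of Cor.~\ref{cor:stat} expresses $R$, the sequence $T_k$, and the measure $\mu^*$ as limits of quantities attached to Poisson sources on the continuum UST. They are therefore invariants of the scaling limit. The argument does not give the value of $R$, and it would be interesting to know whether conformal invariance determines it explicitly.

We obtain no rate of convergence. In particular, we do not prove that $N_kR^k$ converges, which is the strongest form of the Horton law considered in \cite{KZsurvey}. Nor do we prove that $T_{k+1}/T_k$ converges; if it does, Thm.~\ref{thm:Tok} identifies the limit as $R^{5/8}$.

For Galton-Watson trees, pruning acts on a generating function, and attraction is proved by iterating that action \cite{KZ}. The present argument uses no formula for the pruned law. It uses the conditional independence of disjoint basins given their shapes, a bound on their joint occurrence, the freedom to refill a shape, and a scaling limit. Planarity enters mainly through Lem.~\ref{lem:disj} and (U4). Finding substitutes for these would be a first step towards Horton laws for the UST in three dimensions.

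\end{document}
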